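\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cl}{\mathcal L}
\newcommand{\cc}{\mathcal C}
\newcommand{\cm}{\mathcal M}
\newcommand{\ck}{\mathcal K}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Uniqueness of anisotropic solitary waves]{Uniqueness and non-degeneracy of the solitary waves for anisotropic nonlinear Schr\"odinger models}
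\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation
$$
-\p_{xx}\phi+(-\p_{yy})^s\phi+\om\phi=\phi^{p-1}\quad\text{in }\R^2
$$
has exactly one positive solution of finite energy, up to translations, for all $0<s<1$, $\om>0$ and $2<p<\frac{2(1+s)}{1-s}$, and that this solution is non-degenerate. No minimality or spectral condition is assumed. Uniqueness had been obtained by Gou, Hajaiej and Stefanov for ground states, either under a non-degeneracy hypothesis or for $s$ close to $1$. Our proof also applies when $y\in\R^m$, and it gives the uniqueness of all positive finite energy solutions of the subcritical equation $(-\Delta)^s\phi+\om\phi=\phi^{p-1}$ in $\R^m$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the standing waves of
\begin{equation}\label{nls}
\mathrm{i}u_t-\p_{xx}u+(-\p_{yy})^su=|u|^{p-2}u\quad\text{in }\R\times\R^2,
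\end{equation}
where $0<s<1$ and $p>2$. The function $u=e^{-\mathrm{i}\om t}\phi$, $\om>0$, solves \eqref{nls} when
\begin{equation}\label{profile}
-\p_{xx}\phi+(-\p_{yy})^s\phi+\om\phi=|\phi|^{p-2}\phi\quad\text{in }\R^2 .
\end{equation}
For $s=\frac12$, \eqref{nls} is the half-wave Schr\"odinger equation, and \eqref{profile} also describes the solitary waves of the Benjamin--Ono--Zakharov--Kuznetsov equation \cite{EPB}. In that case Bahri, Ibrahim and Kikuchi \cite{BIK} constructed ground states and raised the problems of their uniqueness and non-degeneracy. Non-degeneracy means that the kernel of the linearized operator
$$
\cl_+=-\p_{xx}+(-\p_{yy})^s+\om-(p-1)\phi^{p-2}
$$
is spanned by $\phi_x$ and $\phi_y$.

Gou, Hajaiej and Stefanov \cite{GHS} showed that the range of existence is
$$
2<p<p_s:=\frac{2(1+s)}{1-s},
$$
and they determined when the ground states are spectrally stable. They also obtained two partial uniqueness results, which to our knowledge are the best available. The first \cite[Theorem 1.3]{GHS} assumes that, for ground states, $\cl_+$ has no kernel among the functions even in $x$ and in $y$. The second \cite[Theorem 1.4]{GHS} gives uniqueness and non-degeneracy of ground states for $s$ in an unspecified neighborhood of $1$.

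More is known for the isotropic equation $(-\Delta)^s\phi+\om\phi=\phi^{p-1}$. Kwong \cite{K} proved uniqueness of positive solutions for $s=1$. For $s<1$, uniqueness and non-degeneracy of ground states are due to Frank and Lenzmann \cite{FL} and to Frank, Lenzmann and Silvestre \cite{FLS}. Their proofs count the sign changes of radial eigenfunctions, which is not possible for \eqref{profile}. Uniqueness among all positive solutions has been proved on the line: for $p=3$ by Amick and Toland \cite{AT} ($s=\frac12$) and Fall and Weth \cite{FaW}, and recently in a larger part of the subcritical range by Jiang, Zeng and Zhou \cite{JZZ}. See also \cite{SZZ} for mixed operators on the line.

\subsection{Main results}
Let $H^{1,s}(\R^2)$ be the space of $w\in L^2(\R^2)$ such that $w_x$ and $D_y^sw:=(-\p_{yy})^{s/2}w$ belong to $L^2(\R^2)$. A \emph{positive solution} is a nonzero, nonnegative weak solution in $H^{1,s}(\R^2)$. A \emph{ground state} is a nonzero, possibly complex-valued, solution of least energy.

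\begin{theorem}[Uniqueness]\label{th:uniq}
Let $0<s<1$, $\om>0$ and $2<p<p_s$. Then \eqref{profile} has exactly one positive solution $\phi$, up to translations. The ground states are the functions $e^{\mathrm{i}\theta}\phi(\cdot-x_0,\cdot-y_0)$ with $\theta,x_0,y_0\in\R$.
\end{theorem}

\begin{theorem}[Non-degeneracy]\label{th:nd}
Let $0<s<1$, $\om>0$ and $2<p<p_s$, and let $\phi$ be a positive solution of \eqref{profile}. Then $\cl_+$ has exactly one negative eigenvalue, which is simple, and
$$
\Ker(\cl_+)=\spn[\phi_x,\phi_y].
$$
\end{theorem}

These results cover the whole range of existence. They also determine the cases of equality in the Gagliardo--Nirenberg inequality of Esfahani \cite{E},
\begin{equation}\label{gn}
\|w\|_p\le C\|w\|_2^{\vartheta_0}\|w_x\|_2^{\vartheta_1}\|D_y^sw\|_2^{\vartheta_2},\qquad
\vartheta_1=\frac{p-2}{2p},\quad \vartheta_2=\frac{p-2}{2sp},\quad \vartheta_0=1-\vartheta_1-\vartheta_2 .
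\end{equation}

\begin{corollary}\label{cor}
For $2<p<p_s$, the optimizers of \eqref{gn} are the functions $c\,\phi(a(x-x_0),b(y-y_0))$ with $c\in\mathbb C\setminus\{0\}$, $a,b>0$ and $x_0,y_0\in\R$.
\end{corollary}

The dimension of $y$ plays no role in the argument, and the variable $x$ may be absent.

\begin{theorem}[Other dimensions]\label{th:dim}
Let $n\in\{0,1\}$, $m\ge1$, $0<s<1$, $\om>0$, and let $p>2$ satisfy $(\frac n2+\frac m{2s})(p-2)<p$. Then
$$
-\Delta_x\phi+(-\Delta_y)^s\phi+\om\phi=\phi^{p-1}\quad\text{in }\R^n\times\R^m
$$
has exactly one positive solution in the energy space, up to translations. The linearized operator has Morse index one, and its kernel is spanned by the first derivatives of $\phi$.
\end{theorem}

For $n=0$ this says that every positive solution in $H^s(\R^m)$ is a translate of the ground state of \cite{FL,FLS}, for all $s$ and all subcritical $p$. We do not treat $n\ge2$, because Proposition \ref{prop:weight} uses that $x$ is one-dimensional.

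\begin{rmk}
In place of counting sign changes, we compare the primitives $Ig(x,y)=\int_0^yg(x,y')\,dy'$. The basic observation is that the fractional heat flow preserves the monotonicity in $y$ of a quotient $Id/I\psi$ whenever $\psi$ decreases in $|y|$. This leads to a cone which is invariant under $e^{-t\cl_+}$ and contains a second even eigenfunction. A correlation inequality shows that this eigenfunction is not orthogonal to $\phi$, so its eigenvalue is not zero. If the eigenvalue were negative, the nonlinear heat flow would lead to another solution, whose norms are incompatible with the Pohozaev identity.
\end{rmk}

\begin{rmk}
Several tools are borrowed. The relations $\phi,\phi^{p-1}\perp\Ker(\cl_+)$ play the same role as in \cite{FL,FLS}. Lemma \ref{le:cheb} belongs to the classical theory of total positivity \cite{Ka}, and the inequality in Lemma \ref{le:bier} is due to Biernacki \cite{Bi}. Monotonicity of a quotient of primitives is known in probability as the reversed hazard rate order \cite{SS}. Looking for a monotone second eigenfunction is an idea from the theory of monotone Markov chains \cite{KK}, and Lemma \ref{le:corr} is modeled on the FKG inequality \cite{FKG}. Threshold solutions are a standard device for semilinear heat equations \cite{QS}, and the iteration in Section \ref{sec:uniq} is the power method of Boyd \cite{Bo}.
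\end{rmk}

Section \ref{sec:prelim} collects basic facts on positive solutions and on the heat flow. In Section \ref{sec:cones} we construct the invariant cones. Theorem \ref{th:nd} is proved in Section \ref{sec:nd}, Theorem \ref{th:uniq} and Corollary \ref{cor} in Section \ref{sec:uniq}, and Theorem \ref{th:dim} in Section \ref{sec:dim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces and kernels}
By scaling we take $\om=1$. Put
$$
q=p-1,\qquad \nu=\frac12+\frac1{2s},\qquad A=-\p_{xx}+(-\p_{yy})^s+1 .
$$
The condition $p<p_s$ reads $\nu(p-2)<p$. The equation and its energy are
\begin{equation}\label{eq}
Au=u^q,\qquad E(w)=\frac12\dpr{Aw}{w}-\frac1p\|w\|_p^p .
\end{equation}
Let $X=L^1(\R^2)\cap C_0(\R^2)$ and $X^1=\{w\in X:w_x\in X\}$. Functions in $X^1$ are integrable on every line $x=\mathrm{const}$. A function is \emph{axially symmetric} if it is even in $x$ and in $y$, and $L^r_a$ denotes the axially symmetric part of $L^r(\R^2)$. Such a function is \emph{bell-shaped} if it is also nonnegative and nonincreasing in $|x|$ and in $|y|$.

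Write $P_t=e^{-t(-\p_{yy})^s}$ and $S(t)=e^{-tA}=e^{-t}e^{t\p_{xx}}P_t$. By subordination, the kernel of $P_t$ is a mixture of centered Gaussians. Hence $S(t)$ preserves evenness and monotonicity in each variable. Its kernel has $L^r$ norm $Ce^{-t}t^{-\nu(1-1/r)}$. Therefore the kernel $\ck$ of $A^{-1}=\int_0^\infty S(t)\,dt$ is positive and strictly decreasing in $|x|$ and $|y|$, and
\begin{equation}\label{kernel}
\ck\in L^r\quad\text{if }\nu(1-1/r)<1,\qquad \p_x\ck\in L^1 .
\end{equation}
By Young's inequality, $A^{-1}:L^{r'}\to L^r$ is bounded for $2\le r<p_s$. Equivalently, $H^{1,s}\subset L^r$ for these $r$.

\begin{lemma}\label{le:comp}
A set of bell-shaped functions which is bounded in $H^{1,s}$ is precompact in $L^p$.
\end{lemma}

\begin{proof}
Let $\rho_\delta$ be a compactly supported mollifier. As $\delta\to0$, $\rho_\delta*w\to w$ in $L^2$ uniformly on the set, hence also in $L^p$ by interpolation. By monotonicity, the $L^2$ norm of $w$ on the unit ball centered at $z$ is $O(|z|^{-1/2})$. So, for fixed $\delta$, the functions $\rho_\delta*w$ are bounded, equicontinuous and uniformly small at infinity. They form a set which is precompact in $L^\infty$ and bounded in $L^2$, hence precompact in $L^p$.
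\end{proof}

\subsection{Positive solutions and the Pohozaev identity}
The next two lemmas are essentially known, see \cite{FeW,GHS}. We include proofs for arbitrary positive solutions.

\begin{lemma}\label{le:basic}
Let $u$ be a positive solution of \eqref{eq}, and let $L=A-qu^{q-1}$.
\begin{enumerate}
\item[(i)] We have $u\in X^1\cap H^1$ and $u>0$. After a translation, $u$ is axially symmetric and strictly decreasing in $|x|$ and in $|y|$.
\item[(ii)] The essential spectrum of $L$ is $[1,\infty)$. The lowest eigenvalue $\la_1$ is negative and simple, with a positive eigenfunction $\psi_*$, $\|\psi_*\|_2=1$. Eigenfunctions with eigenvalue $\la\le0$ belong to $X^1$. Moreover, $A-u^{q-1}\ge0$.
\item[(iii)] On the functions odd in $x$, $L$ is nonnegative with kernel $\spn[u_x]$, and $u_x<0$ a.e.\ in $\{x>0\}$. The same holds with $y$ in place of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
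(i) We have $u=\ck*u^q$. If $u\in L^r$ with $r\ge p$, then \eqref{kernel} and $(p-2)/p<1/\nu$ allow us to lower $1/r$ by a fixed amount, or to zero. So $u\in L^\infty$. Since $\ck\in L^1$, we can also replace $r$ by $\max(1,r/q)$, so $u\in L^1$. The integral equation now gives $u\in X^1$ and $u>0$. A difference quotient $g$ of $u$ satisfies $\|Ag\|_2\le C\|g\|_2$. Thus half of its $L^2$ norm is carried by a fixed bounded set of frequencies, and $\|g\|_2\le C\|u\|_2$. Hence $u\in H^1$ and $Lu_x=Lu_y=0$.

For the symmetry we use moving planes in integral form \cite{CLO}. Let $z^\la$ be the reflection of $z$ in the boundary of $\Sigma_\la=\{y>\la\}$, and let $u^\la(z)=u(z^\la)$. For $z\in\Sigma_\la$,
\begin{equation}\label{mp}
u(z)-u^\la(z)=\int_{\Sigma_\la}\big(\ck(z-\zeta)-\ck(z-\zeta^\la)\big)\big(u^q-(u^\la)^q\big)(\zeta)\,d\zeta ,
\end{equation}
and the kernel here is positive. With $\Omega_\la=\Sigma_\la\cap\{u>u^\la\}$, this gives
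$$
\|u-u^\la\|_{L^p(\Omega_\la)}\le C\|u\|_{L^p(\Omega_\la)}^{p-2}\|u-u^\la\|_{L^p(\Omega_\la)} .
$$
So $\Omega_\la$ is empty whenever $\|u\|_{L^p(\Omega_\la)}$ is small, in particular for large $\la$. Let $\la_0$ be the least number such that $\Omega_\la=\emptyset$ for all $\la\ge\la_0$. It is finite because $u\in C_0$. If $u\not\equiv u^{\la_0}$, then $u<u^{\la_0}$ in $\Sigma_{\la_0}$ by \eqref{mp}. Then $\|u\|_{L^p(\Omega_\la)}\to0$ as $\la\to\la_0$, contrary to the choice of $\la_0$. Thus $u\equiv u^{\la_0}$. For $\la>\la_0$ we have $u\not\equiv u^\la$, so $u<u^\la$ in $\Sigma_\la$, which is the strict monotonicity. The variable $x$ is treated in the same way.

(ii), (iii) The essential spectrum is given by Weyl's theorem, and $\la_1<0$ because
\begin{equation}\label{Lu}
Lu=-(q-1)u^q .
\end{equation}
The semigroup $S(t)$ is positivity improving on $L^2(\R^2)$. It is also positivity improving on the odd functions, viewed as functions on a half-plane. By the Dyson series, the same is true after subtracting a bounded nonnegative potential from $A$. By the Perron--Frobenius theorem \cite[Section XIII.12]{RS}, in each case a lowest eigenvalue is simple and has an a.e.\ positive eigenfunction. That eigenfunction cannot be orthogonal to a nonnegative one. Applying this to $u$, $-u_x$ and $-u_y$ gives $A-u^{q-1}\ge0$ and (iii).

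Finally, $|e^{-tL}v|\le e^{Ct}S(t)|v|$, so $e^{-L}:L^2\to L^\infty$ is bounded and eigenfunctions are bounded. In the equation $v=(A-\la)^{-1}(qu^{q-1}v)$, H\"older's inequality raises the exponent $1/r$ of $v$ to $\min(1,1/r+q-1)$. Hence $v\in L^1$, and then $v\in X^1$.
\end{proof}

From now on, positive solutions are translated as in (i).

\begin{lemma}\label{le:poh}
Every positive solution $u$ satisfies $u\perp\Ker(L)$ and
\begin{equation}\label{poh}
\|u\|_2^2=\vartheta_0\|u\|_p^p,\qquad E(u)=\Big(\frac12-\frac1p\Big)\|u\|_p^p,\qquad\text{where }\vartheta_0=1-\nu\,\frac{p-2}p>0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $u_\om=\om^{1/(p-2)}u(\om^{1/2}x,\om^{1/(2s)}y)$ solves $Au_\om=u_\om^q-(\om-1)u_\om$. As $\om\downarrow1$ we have $\|u_\om-u\|_\infty\to0$. Since $u$ is bell-shaped and integrable, we also have $\|u_\om-u\|_1=O(\om-1)$. Hence
$$
L(u_\om-u)=-(\om-1)u+o(\om-1)\quad\text{in }L^1 .
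$$
Elements of $\Ker(L)$ are bounded, so they are orthogonal to $u$. Similarly,
$$
(\om-1)\dpr{u}{u_\om}=\int(uu_\om^q-u^qu_\om)=\frac{p-2}p\int(u_\om^p-u^p)+o(\om-1).
$$
As $\|u_\om\|_p^p=\om^{p/(p-2)-\nu}\|u\|_p^p$, this gives the first identity. The second follows from $\dpr{Au}{u}=\|u\|_p^p$.
\end{proof}

\subsection{The heat flow and its discretization}
We use the following standard facts about
\begin{equation}\label{heat}
w_t+Aw=w^q .
\end{equation}
For nonnegative data in $X$ there is a unique mild solution in $X$. It is nonnegative, it obeys the comparison principle, and it exists as long as $\|w(t)\|_\infty$ stays bounded. For $t>0$, $w(t)\in X\cap H^{1,s}$ depends in a $C^1$ way on the data, and $\frac d{dt}E(w)=-\|w_t\|_2^2$ a.e.

For $\eps>0$ let $f(a)=a+\eps a^q$. We approximate \eqref{heat} and its linearization by
\begin{equation}\label{scheme}
w_{k+1}=S(\eps)f(w_k),\qquad z_{k+1}=S(\eps)\big(f'(w_k)z_k\big).
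\end{equation}
Then $w_k=S(k\eps)w_0+\eps\sum_{j<k}S((k-j)\eps)w_j^q$, which is a Riemann sum for Duhamel's formula, and similarly for $z_k$. The discrete Gronwall inequality therefore gives the following. If $w$ solves \eqref{heat} on $[0,T]$ and $w_0\to w(0)$ in $X$ as $\eps\to0$, then
\begin{equation}\label{conv}
\max_{k\eps\le T}\|w_k-w(k\eps)\|_X\to0 .
\end{equation}
If $w_0=u$ is a positive solution, $Y$ is $X$ or $L^2$, and $z_0\in Y$, then
\begin{equation}\label{convlin}
\max_{k\eps\le T}\|z_k-e^{-k\eps L}z_0\|_Y\to0 .
\end{equation}

\section{Invariant cones}\label{sec:cones}

\subsection{Inequalities in one variable}
Recall that $I\beta(y)=\int_0^y\beta$. Let $b\ge0$ be bounded and nonincreasing on $(0,\infty)$, with $b(\infty)=0$, and let $b\beta$ be integrable. By Fubini's theorem,
\begin{equation}\label{parts}
\int_0^\infty b\beta\,dy=\int_0^\infty I\beta\,d\mu_b,\qquad \mu_b=-db\ge0 .
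\end{equation}
For bounded even $\beta$ we have $IP_t\beta(y)=\int_0^\infty\beta\,P_t1_{[-y,y]}$, and $P_t1_{[-y,y]}$ is nonincreasing on $(0,\infty)$. Thus \eqref{parts} has the following two consequences, where $b\ge0$ is any bounded nonincreasing function:
\begin{equation}\label{pos}
I\beta\ge0\text{ on }(0,y]\ \Rightarrow\ I(b\beta)(y)\ge0;\qquad
I\beta\ge0\text{ on }(0,\infty)\ \Rightarrow\ IP_t\beta\ge0\text{ on }(0,\infty).
\end{equation}

A positive function $K$ of two variables is called $TP_2$ if $K(x_2,\cdot)/K(x_1,\cdot)$ is nondecreasing whenever $x_1\le x_2$. This condition is symmetric in the two variables.

\begin{lemma}\label{le:cheb}
Let $\mu\neq0$ be a positive measure on an interval, and assume that the integrals below converge absolutely.
\begin{enumerate}
\item[(i)] Let $F_1,F_2>0$ and $h_1\le h_2$, with $F_2/F_1$ and $h_1$ nondecreasing. Then
$$
\frac{\int h_1F_1\,d\mu}{\int F_1\,d\mu}\le\frac{\int h_2F_2\,d\mu}{\int F_2\,d\mu}.
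$$
\item[(ii)] If $K$ is $TP_2$, $F>0$ and $G/F$ is nondecreasing, then $\int K(x,\cdot)G\,d\mu\big/\int K(x,\cdot)F\,d\mu$ is nondecreasing in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be the left side in (i). Choose $y_0$ such that $h_1\le c$ to its left and $h_1\ge c$ to its right, and integrate the inequality $(h_2-c)F_2\ge\frac{F_2(y_0)}{F_1(y_0)}(h_1-c)F_1$. Part (ii) is the case $F_i=K(x_i,\cdot)F$, $h_i=G/F$.
\end{proof}

For a positive continuous function $\alpha$ on $[0,\infty)$, define the running mean and covariance
$$
\langle g\rangle_\alpha=\frac{I(g\alpha)}{I\alpha},\qquad
\Cov_\alpha(g,h)=\langle gh\rangle_\alpha-\langle g\rangle_\alpha\langle h\rangle_\alpha .
$$
These are functions of $y>0$. Let $\cm(\alpha)$ be the set of continuous $g$ for which $\langle g\rangle_\alpha$ is nonincreasing, or equivalently $g\le\langle g\rangle_\alpha$. It is a convex cone, and it contains the continuous nonincreasing functions.

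\begin{lemma}\label{le:bier}
Let $g,h\in\cm(\alpha)$. Then $\Cov_\alpha(g,h)\ge0$. If $g,h\ge0$, then $gh\in\cm(\alpha)$. If $h>0$, then $\cm(\alpha)\subset\cm(h\alpha)$.
\end{lemma}

\begin{proof}
The function $I\alpha\cdot\Cov_\alpha(g,h)$ vanishes at $0$, and its derivative is $\alpha(g-\langle g\rangle_\alpha)(h-\langle h\rangle_\alpha)\ge0$. For $g,h\ge0$ it follows that $\langle gh\rangle_\alpha\ge\langle g\rangle_\alpha\langle h\rangle_\alpha\ge gh$. For $h>0$ it follows that $\langle g\rangle_{h\alpha}\ge\langle g\rangle_\alpha\ge g$.
\end{proof}

The next lemma is the property of the fractional Laplacian on which the paper rests.

\begin{lemma}\label{le:frac}
Let $\alpha,\beta$ be bounded even functions on $\R$, with $\alpha$ positive, continuous and nonincreasing on $[0,\infty)$. If $I\beta/I\alpha$ is nondecreasing on $(0,\infty)$, then so is $IP_t\beta/IP_t\alpha$.
\end{lemma}

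\begin{proof}
Call an even probability measure \emph{good} if convolution with it preserves the set of pairs $(\alpha,\beta)$ satisfying the hypotheses. Convolutions of good measures are good, and so are weak limits which are probability measures.

Let $R=\la^2(\la^2-\p_{yy})^{-1}$ with $\la>0$. We claim that the kernel of $(1-a)+aR$ is good for $0\le a\le1$. Put $F=I\alpha$, $G=I\beta$, $\tilde F=IR\alpha$ and $\tilde G=IR\beta$. Then
\begin{equation}\label{green}
\tilde G(y)=k_2(y)\int_0^yk_1G\,d\mu+k_1(y)\int_y^\infty k_2G\,d\mu ,
\end{equation}
and likewise for $\tilde F$, where $k_1=\sinh\la y$, $k_2=e^{-\la y}$ and $d\mu=\la\,dy$. We only use that $k_1$ is increasing and convex with $k_1(0)=0$, and that $k_2$ is positive and decreasing.

Write $[F,G]=FG'-F'G$, so that $[F,G]\ge0$ a.e. The kernel $k_1(\min(y,y'))\,k_2(\max(y,y'))$ is $TP_2$ because $k_1/k_2$ is increasing. Hence $[\tilde F,\tilde G]\ge0$ by Lemma \ref{le:cheb}(ii). The claim will follow from
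\begin{equation}\label{cross}
[\tilde F,G]+[F,\tilde G]\ge0\quad\text{a.e.}
\end{equation}
Fix a point $y>0$ at which $G$ is differentiable. The left side of \eqref{cross} is unchanged if we subtract a multiple of $\alpha$ from $\beta$. So we may assume that $G(y)=0$. Then $G\le0$ on $(0,y)$ and $G\ge0$ on $(y,\infty)$. At the point $y$ we get $[\tilde F,G]=\tilde FG'\ge0$ and
$$
\frac{[F,\tilde G]}{F^2}=\Big(\frac{k_2}F\Big)'\int_0^yk_1G\,d\mu+\Big(\frac{k_1}F\Big)'\int_y^\infty k_2G\,d\mu .
$$
Since $F$ is increasing and concave with $F(0)=0$, the quotient $k_2/F$ decreases and $k_1/F$ increases. Both terms are therefore nonnegative, and the claim is proved.

Thus the measure with Fourier transform $1-a\eta^2/(\eta^2+\la^2)$ is good. Taking powers and limits, so is the one with transform $\exp(-a\eta^2/(\eta^2+\la^2))$, for every $a>0$. Finally,
$$
|\eta|^{2s}=c_s\int_0^\infty\frac{\eta^2}{\eta^2+\la^2}\,\la^{2s-1}\,d\la,\qquad c_s>0 .
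$$
Riemann sums and L\'evy's continuity theorem show that the kernel of $P_t$ is good.
\end{proof}

\subsection{Weights and cones}
For functions on the plane, $I$ acts in the variable $y$, and monotonicity refers to the quadrant $x\ge0$, $y>0$. A relation $g\in\cm(\alpha)$ is understood on each half-line $x=\mathrm{const}\ge0$.

\begin{definition}
A \emph{weight} is a positive, axially symmetric function $\psi\in X$, nonincreasing in $|y|$, such that $I\psi$ is $TP_2$. Its \emph{cone} $\cc(\psi)$ is the set of axially symmetric $d\in X$ such that $Id/I\psi$ is nondecreasing in $x$ and in $y$. A pair $(w,\psi)$ is \emph{admissible} if $w$ and $\psi$ are weights, $w$ is bell-shaped, and $w\in\cc(\psi)$.
\end{definition}

The set $\cc(\psi)$ is a convex cone containing both $\psi$ and $-\psi$. The monotonicity conditions in the definition pass to uniform limits, provided that the limiting weights are positive. If $\psi_x$ is continuous, then $\p_x\log I\psi=\langle\psi_x/\psi\rangle_\psi$. Hence
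\begin{equation}\label{infin}
I\psi\text{ is }TP_2\quad\Longleftrightarrow\quad-\psi_x/\psi\in\cm(\psi).
\end{equation}
Let $\psi$ be a weight and $d\in\cc(\psi)$, and let $b=b(y)\ge0$ be nonzero, bounded, nonincreasing and integrable. By \eqref{parts} and Lemma \ref{le:cheb}(i),
\begin{equation}\label{frozen}
\frac{\int_0^\infty b(y)d(x,y)\,dy}{\int_0^\infty b(y)\psi(x,y)\,dy}\quad\text{is nondecreasing in }x .
\end{equation}

\begin{lemma}\label{le:semi}
If $\psi$ is a weight and $d\in\cc(\psi)$, then $S(t)\psi$ is a weight and $S(t)d\in\cc(S(t)\psi)$.
\end{lemma}

\begin{proof}
Consider first $P_t$. Apply Lemma \ref{le:frac} to the pairs $(\psi(x_1,\cdot),\psi(x_2,\cdot))$, $x_1\le x_2$, and $(\psi(x,\cdot),d(x,\cdot))$. It shows that $P_t\psi$ is a weight and that $IP_td/IP_t\psi$ is nondecreasing in $y$. Monotonicity in $x$ is \eqref{frozen} with $b=P_t1_{[-y,y]}$.

The operator $e^{t\p_{xx}}$ commutes with $I$. On even functions it acts through the kernel
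$$
K(x,x')=(\pi t)^{-1/2}e^{-(x^2+x'^2)/4t}\cosh(xx'/2t),\qquad x,x'\ge0,
$$
which is $TP_2$. Apply Lemma \ref{le:cheb}(ii) to the pairs $(I\psi(\cdot,y_1),I\psi(\cdot,y_2))$, $y_1\le y_2$, and $(I\psi(\cdot,y),Id(\cdot,y))$. This gives the weight property and the monotonicity in $x$. Monotonicity in $y$ follows from Lemma \ref{le:cheb}(i), with $d\mu=K(x,x')\,dx'$, $F_i=I\psi(\cdot,y_i)$ and $h_i=Id(\cdot,y_i)/F_i$.
\end{proof}

\begin{lemma}\label{le:mult}
Let $\psi\in X^1$ be a weight and $d\in\cc(\psi)\cap X^1$. Let $b>0$ be bounded, axially symmetric and nonincreasing in $|y|$, with $b$ and $b_x$ continuous. If $-b_x/b\in\cm(b\psi)$, then $b\psi$ is a weight and $bd\in\cc(b\psi)$.
\end{lemma}

\begin{proof}
The functions $-\psi_x/\psi$ and $-d/\psi$ belong to $\cm(\psi)$, and $\cm(\psi)\subset\cm(b\psi)$ by Lemma \ref{le:bier}. Hence $b\psi$ is a weight by \eqref{infin}, and $I(bd)/I(b\psi)$ is nondecreasing in $y$. Fix $x_0\ge0$ and put $b_0=b(x_0,\cdot)$. At $x=x_0$,
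$$
\p_x\frac{I(bd)}{I(b\psi)}=\p_x\frac{I(b_0d)}{I(b_0\psi)}+\Cov_{b\psi}\Big(-\frac d\psi,-\frac{b_x}b\Big).
$$
The first term is nonnegative by \eqref{frozen}, and the second by Lemma \ref{le:bier}.
\end{proof}

\begin{proposition}\label{prop:inv}
Let $w,\psi,d\in X^1$, with $(w,\psi)$ admissible and $d\in\cc(\psi)$. Put
$$
\tilde w=S(\eps)f(w),\qquad\tilde\psi=S(\eps)(f'(w)\psi),\qquad\tilde d=S(\eps)(f'(w)d).
$$
Then $\tilde w,\tilde\psi,\tilde d\in X^1$, the pair $(\tilde w,\tilde\psi)$ is admissible, and $\tilde d\in\cc(\tilde\psi)$.
\end{proposition}

\begin{proof}
We have $S(\eps)X\subset X^1$. By Lemma \ref{le:semi}, it suffices to check the remaining properties for $f(w)$, $f'(w)\psi$ and $f'(w)d$.

The function $\theta=-w_x/w$ is nonnegative and belongs to $\cm(w)$. Since $w\in\cc(\psi)$, we have $\psi/w\in\cm(w)$, so $\cm(w)\subset\cm(\psi)$. For $b=1+aw^{q-1}$ with $a>0$, Lemma \ref{le:bier} gives
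$$
-\frac{b_x}b=\frac{a(q-1)w^{q-1}}{1+aw^{q-1}}\,\theta\in\cm(w)\subset\cm(bw)\cap\cm(b\psi),
$$
because the factor in front of $\theta$ is positive and nonincreasing in $y$. We apply Lemma \ref{le:mult} twice. With $a=\eps$ and the weight $w$, it shows that $f(w)$ is a weight. With $a=\eps q$ and the weight $\psi$, it shows that $f'(w)\psi$ is a weight whose cone contains $f'(w)d$ and $f'(w)w$.

Clearly $f(w)$ is bell-shaped. To see that $f(w)\in\cc(f'(w)\psi)$, it remains to show that
$$
\frac{If(w)}{I(f'(w)w)}=\frac{1+\eps W}{1+\eps qW},\qquad W=\langle w^{q-1}\rangle_w,
$$
is nondecreasing in both variables. This holds because $W$ is nonincreasing in $y$, and
\[
W_x=-(q-1)\langle w^{q-1}\theta\rangle_w-\Cov_w(w^{q-1},\theta)\le0.\qedhere
\]
\end{proof}

\subsection{A correlation inequality}

\begin{lemma}\label{le:corr}
Let $w,\psi,d\in X^1$, with $(w,\psi)$ admissible and $d\in\cc(\psi)$. If $\dpr{d}{w}=0$, then $\dpr{d}{w^q}\le0$. The inequality is strict if $d\ne0$ and $w$ is strictly decreasing in $|x|$ and in $|y|$.
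\end{lemma}

\begin{proof}
Since $\psi$ is nonincreasing in $y$, we have $-w_x/w\in\cm(w)\subset\cm(w\psi)$. By Lemma \ref{le:mult}, $\sigma=w\psi$ is a weight and $wd\in\cc(\sigma)$. For $x\ge0$ put
$$
\Sigma(x)=\int_0^\infty\sigma\,dy,\qquad h(x)=\frac1{\Sigma(x)}\int_0^\infty wd\,dy,\qquad B(x)=\frac1{\Sigma(x)}\int_0^\infty w^{q-1}\sigma\,dy .
$$
Then $h$ is nondecreasing and $\int_0^\infty h\Sigma\,dx=0$. Since $I\sigma$ is $TP_2$, the quotient $I\sigma/\Sigma$ is nonincreasing in $x$. So is $w^{q-1}$, and \eqref{parts} shows that $B$ is nonincreasing. Finally, $I(wd)\le hI\sigma$. By \eqref{parts} and the opposite monotonicity of $h$ and $B$,
$$
\frac14\dpr{d}{w^q}=\int_0^\infty\!\!\int_0^\infty w^{q-1}\,wd\,dy\,dx\le\int_0^\infty hB\Sigma\,dx\le0 .
$$
Suppose that $w$ is strictly decreasing and that equality holds throughout. Then $B$ is strictly decreasing, so equality in the second step gives $h=0$. The measures $\mu_{w^{q-1}(x,\cdot)}$ have full support, so equality in the first step gives $I(wd)=0$. Hence $d=0$.
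\end{proof}

\section{Non-degeneracy of the waves}\label{sec:nd}

Throughout this section $u$ is an arbitrary positive solution of \eqref{eq}. Let $\la_2$ be the second min-max value of $L$ on $L^2_a$. Our aim is to prove that $\la_2>0$.

\subsection{Positive solutions are weights}

\begin{proposition}\label{prop:weight}
The function $Iu$ is $TP_2$. Thus $u$ is a weight.
\end{proposition}

\begin{proof}
Let $w\in X$ be positive and bell-shaped. Let $z\in L^2\cap L^\infty$ be odd in $x$, even in $y$ and continuous in $\{x>0\}$. We say that $z$ \emph{controls} $w$ if
\begin{equation}\label{control}
Iw(x_1,y_2)\,Iw(x_2,y_1)-Iw(x_1,y_1)\,Iw(x_2,y_2)\le Iw(x_1,y_2)\,Iz(x_2,y_1)
\end{equation}
whenever $|x_1|\le x_2$, $x_2>0$ and $0<y_1\le y_2$. Taking $x_1=x_2$, we see that this forces $Iz\ge0$ in the quadrant. We have to show that $0$ controls $u$.

\emph{Step 1. If $z$ controls $w$, then $P_\eps(f'(w)z)$ controls $P_\eps f(w)$.}
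Fix $x_1,x_2$ and put $\alpha=w(x_1,\cdot)$, $\beta=w(x_2,\cdot)$ and $\zeta=z(x_2,\cdot)$. Let
$$
h(y)=\inf_{y'\ge y}\frac{I\beta(y')}{I\alpha(y')}\in[0,1].
$$
This function is continuous and nondecreasing, and $hI\alpha\le I\beta$. At a point of equality, the concave function $I\beta$ touches $hI\alpha$ from above. Near any other point $h$ is constant, so $hI\alpha$ is concave there. A continuous function which is locally touched from above by a concave function at every point is concave. Hence $hI\alpha=I\gamma$, with $\gamma$ bounded, nonnegative and nonincreasing. We extend $\gamma$ evenly. By \eqref{control},
$$
0\le I(\beta-\gamma)\le I\zeta .
$$
By convexity, $f'(\gamma)(\beta-\gamma)\le f(\beta)-f(\gamma)\le f'(\beta)(\beta-\gamma)$. Therefore \eqref{pos} gives
\begin{equation}\label{sandwich}
0\le I\big(f(\beta)-f(\gamma)\big)\le I\big(f'(\beta)\zeta\big).
\end{equation}

Next we show that $If(\gamma)/If(\alpha)$ is nondecreasing. For a.e.\ $y$, with $\kappa=h(y)$, we have $\gamma(y)\ge\kappa\alpha(y)$ and $I\gamma\le\kappa I\alpha$ on $(0,y]$. As above, the latter implies $If(\gamma)(y)\le If(\kappa\alpha)(y)$. Since $\kappa\le1$, the quotient $f(\kappa a)/f(a)$ is nonincreasing in $a$. Hence
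$$
If(\gamma)(y)\le If(\kappa\alpha)(y)\le\frac{f(\kappa\alpha(y))}{f(\alpha(y))}\,If(\alpha)(y)\le\frac{f(\gamma(y))}{f(\alpha(y))}\,If(\alpha)(y),
$$
which is the asserted monotonicity.

By Lemma \ref{le:frac}, $\tilde h=IP_\eps f(\gamma)/IP_\eps f(\alpha)$ is nondecreasing. By \eqref{sandwich} and \eqref{pos},
$$
\frac{IP_\eps f(\beta)-IP_\eps(f'(\beta)\zeta)}{IP_\eps f(\alpha)}(y_1)\le\tilde h(y_1)\le\tilde h(y_2)\le\frac{IP_\eps f(\beta)}{IP_\eps f(\alpha)}(y_2).
$$
This is \eqref{control} for the new pair.

\emph{Step 2. If $z$ controls $w$, then $e^{t\p_{xx}}z$ controls $e^{t\p_{xx}}w$.}
Fix $y_1,y_2$. Both sides of \eqref{control}, evaluated on the evolved functions, are bounded solutions of the heat equation in $(x_1,x_2)$. The right side is nonnegative for $x_2>0$. The left side is continuous up to $t=0$ and vanishes for $|x_1|=x_2$. The maximum principle in the sector $|x_1|<x_2$ gives the claim.

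\emph{Step 3. Conclusion.}
By Steps 1 and 2, the scheme \eqref{scheme} preserves control. The inequality \eqref{control} also passes to the limit when $w$ converges in $X$ and $z$ converges in $L^2$ to a continuous function: it does so for a.e.\ $x_2$, and then for all $x_2$ by continuity. By \eqref{conv} and \eqref{convlin}, if $z$ controls $u$, then so does $e^{-tL}z$. Letting $t\to\infty$ and using Lemma \ref{le:basic}(iii), we obtain
\begin{equation}\label{proj}
z\text{ controls }u\quad\Longrightarrow\quad\frac{\dpr{z}{u_x}}{\|u_x\|_2^2}\,u_x\text{ controls }u .
\end{equation}
The function $\operatorname{sgn}(x)u$ obviously controls $u$. Hence there is a least $c\ge0$ such that $-cu_x$ controls $u$.

Suppose that $c>0$. Choose $\delta>0$ and a compact interval $J\subset(0,\infty)$ such that $I(-cu_x)\ge2\delta$ on $J\times[1,\infty)$. Choose $R\ge1$ with $\int_R^\infty u(0,y)\,dy\le\delta$. For $w=u$ and $y_1\ge R$, the left side of \eqref{control} is at most
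$$
Iu(x_2,y_1)\big(Iu(x_1,y_2)-Iu(x_1,y_1)\big)\le\delta\,Iu(x_1,y_2).
$$
Let $\varphi\neq0$ be continuous, odd in $x$ and even in $y$, such that in the quadrant $0\le\varphi\le\delta$ and $\varphi$ is supported in $J\times[R,R+1]$. At points of the quadrant where $I\varphi\neq0$, we have $y\ge R$ and $I(-cu_x-\varphi)\ge\delta$. Thus $-cu_x-\varphi$ controls $u$. Since $\dpr{\varphi}{u_x}<0$, \eqref{proj} contradicts the minimality of $c$. Hence $c=0$.
\end{proof}

\subsection{The second eigenvalue is not zero}

\begin{proposition}\label{prop:zero}
Suppose that $\la_2\le0$, and let $\Pi$ be the orthogonal projection onto the corresponding eigenspace in $L^2_a$. Then $\Pi u\ne0$. Consequently $\la_2\neq0$.
\end{proposition}

\begin{proof}
The pair $(u,u)$ is admissible by Proposition \ref{prop:weight}. By Proposition \ref{prop:inv}, \eqref{conv} and \eqref{convlin}, so is $(u,e^{-tL}u)$. As $t\to\infty$, $e^{\la_1t}e^{-tL}u\to\dpr{u}{\psi_*}\psi_*$. The convergence is uniform, because $e^{-L}$ maps $L^2$ to $L^\infty$. Hence $(u,\psi_*)$ is admissible.

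Starting the scheme from this pair, we find that $e^{-tL}d\in\cc(e^{-tL}\psi_*)=\cc(\psi_*)$ for every $d\in\cc(\psi_*)\cap X^1$. Therefore
$$
\Pi d=\lim_{t\to\infty}e^{\la_2t}e^{-tL}\big(d-\dpr{d}{\psi_*}\psi_*\big)\in\cc(\psi_*).
$$

We claim that $\Pi d\neq0$ for some such $d$. Let $h_1,h_2\ge0$ be smooth and even, nondecreasing on $[0,\infty)$, and constant near infinity. Then $d=\p_y\big(h_1(x)h_2(y)I\psi_*\big)$ belongs to $\cc(\psi_*)\cap X^1$. Suppose that a function $v$ in the range of $\Pi$ is orthogonal to all of these. By linearity,
$$
\int_0^\infty v\,\p_y(h_2I\psi_*)\,dy=0\qquad\text{for all }x>0\text{ and }h_2\in C_c^\infty(0,\infty).
$$
So $v(x,\cdot)$ is constant, and $v=0$. This proves the claim.

We have found $v\in\cc(\psi_*)\cap X^1$, $v\ne0$, with $Lv=\la_2v$. If $\dpr{v}{u}=0$, then \eqref{Lu} gives $(q-1)\dpr{v}{u^q}=-\la_2\dpr{v}{u}=0$, contrary to Lemma \ref{le:corr}. Hence $\Pi u\neq0$. Since $u\perp\Ker(L)$ by Lemma \ref{le:poh}, it follows that $\la_2\ne0$.
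\end{proof}

This already gives the non-degeneracy of ground states, since these have Morse index one. For general positive solutions we must also exclude $\la_2<0$.

\subsection{The second eigenvalue is positive}
For $c>0$ and $\tau\ge0$, define $w^{c,\tau}$ as follows. Solve \eqref{heat} with data $cu$, multiply the solution by $e^\tau$ at time $t=1$, and continue by \eqref{heat}. Note that $w^{1,0}\equiv u$, and that $w^{c,\tau}(t)$ is bell-shaped by \eqref{conv}.

\begin{lemma}\label{le:family}
Let $w=w^{c,\tau}$, and let $t>1$ belong to its interval of existence.
\begin{enumerate}
\item[(i)] If $\|w(t)\|_\infty>\|u\|_\infty$, then $\|w(t')\|_\infty\ge\|u\|_\infty$ at all later times $t'$ of existence.
\item[(ii)] If $\|w(t)\|_2<\|u\|_2$, then $\|w(t)\|_p/\|w(t)\|_2\le\|u\|_p/\|u\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps=1/N$. Define $w_k=w_k^{c,\tau}$ by \eqref{scheme} with $w_0=cu$, except that $w_N$ is multiplied by $e^\tau$. These functions exist for all $k,c,\tau$, and they are $C^1$ in $(c,\tau)$ with values in $X$. By \eqref{conv}, it suffices to prove (i) and (ii) for $w_k^{c,\tau}$, $k\ge N$, with $u$ replaced by $u_k:=w_k^{1,0}$.

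Let $\psi_k=\p_cw_k$. The pair $(w_0,\psi_0)=(cu,u)$ is admissible, and $\p_\tau w_N=w_N$. By Proposition \ref{prop:inv}, the pair $(w_k,\psi_k)$ is admissible for every $k$, and $\p_\tau w_k\in\cc(\psi_k)$ for $k\ge N$.

Fix $k\ge N$, and let $F(w)$ be either $w(0,0)=\|w\|_\infty$ or $\|w\|_2^2$. As a function of $c$, $F(w_k)$ has a positive derivative and takes all positive values. So the level set $F(w_k)=F(u_k)$ is a $C^1$ graph $c=c(\tau)$, $\tau\ge0$, with $c(0)=1$. Along it,
$$
d:=\frac{d}{d\tau}w_k^{c(\tau),\tau}=\p_\tau w_k+c'(\tau)\psi_k\in\cc(\psi_k).
$$

(i) Take $F(w)=w(0,0)$. Then $d(0,0)=0$, so $Id/I\psi_k\ge d(0,0)/\psi_k(0,0)=0$. Hence $Iw_k\ge Iu_k$ on the graph. The same holds for $c>c(\tau)$, that is, whenever $\|w_k\|_\infty>\|u_k\|_\infty$. The inequality $Iw_j\ge Iu_j$ then persists for all $j\ge k$, by \eqref{pos} and $f(w_j)-f(u_j)\ge f'(u_j)(w_j-u_j)$. In particular $w_j(0,0)\ge u_j(0,0)$.

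(ii) Take $F(w)=\|w\|_2^2$. Then $\dpr{d}{w_k}=0$, so $\dpr{d}{w_k^q}\le0$ by Lemma \ref{le:corr}. Hence $\|w_k\|_p\le\|u_k\|_p$ on the graph. Next apply Lemma \ref{le:corr}, for any $(c,\tau)$, to the function $w_k-\|w_k\|_2^2\dpr{\psi_k}{w_k}^{-1}\psi_k\in\cc(\psi_k)$. We get
$$
\p_c\log\frac{\|w_k\|_p}{\|w_k\|_2}=\frac{\dpr{\psi_k}{w_k^q}}{\|w_k\|_p^p}-\frac{\dpr{\psi_k}{w_k}}{\|w_k\|_2^2}\ge0 .
$$
Thus $\|w_k\|_p/\|w_k\|_2\le\|u_k\|_p/\|u_k\|_2$ for $c\le c(\tau)$, as required.
\end{proof}

\begin{proposition}\label{prop:gap}
We have $\la_2>0$.
\end{proposition}

\begin{proof}
Suppose not. By Proposition \ref{prop:zero}, $\la_2<0$ and $\Pi u\ne0$.

\emph{Step 1. The energy drops below $E(u)$.}
For $T>1$, the partial derivatives of $w^{c,\tau}(T)$ at $(c,\tau)=(1,0)$ are $Z_1=e^{-TL}u$ and $Z_2=e^{-(T-1)L}u$. As $T\to\infty$,
$$
e^{\la_1T}Z_1\to\dpr{u}{\psi_*}\psi_*,\qquad e^{\la_2(T-1)}(Z_2-e^{\la_1}Z_1)\to(1-e^{\la_1-\la_2})\Pi u
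$$
in $H^{1,s}$. So we can fix $T$ such that $Z_1,Z_2$ are linearly independent and $E''(u)=L$ is negative definite on their span. Since $E'(u)=0$, Taylor's formula gives $E(w^{c,\tau}(T))<E(u)$ for all $(c,\tau)\neq(1,0)$ near $(1,0)$. We fix $\tau>0$ so small that
\begin{equation}\label{drop}
E(w^{c,\tau}(T))<E(u)\qquad\text{for }e^{-\tau}\le c\le1 .
\end{equation}

\emph{Step 2. A threshold solution.}
Let $\mathcal O$ be the set of $c>0$ for which $w=w^{c,\tau}$ is global and tends to $0$ in $X$. By comparison with the equation $a'=-a+a^q$, this happens exactly when $\|w(t)\|_\infty<1$ for some $t>1$. So $\mathcal O$ is open. If $c\ge1$, then $w\ge u$, so $c\notin\mathcal O$. If $\kappa=ce^\tau<1$, then $w\le\kappa u$, because $cu$ and $\kappa u$ are supersolutions. Using $A\ge u^{q-1}$ and $A\ge1$, we then get
$$
\frac12\frac d{dt}\|w\|_2^2\le-(1-\kappa^{q-1})\|w\|_2^2,\qquad t>1 .
$$
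Every bounded solution satisfies
\begin{equation}\label{smooth}
\|w(t+1)\|_\infty\le C\|w(t)\|_2,\qquad t>1,
\end{equation}
so $c\in\mathcal O$ in this case. Therefore $c_*=\sup\mathcal O$ lies in $[e^{-\tau},1]$, and $c_*\notin\mathcal O$.

For $c\in\mathcal O$ and $t>1$, Lemma \ref{le:family}(i) gives $\|w^{c,\tau}(t)\|_\infty\le\|u\|_\infty$. Also $E(w^{c,\tau}(t))\ge0$, since the energy decreases and the $L^p$ norm tends to zero. Both bounds pass to $c=c_*$. Hence $w=w^{c_*,\tau}$ is global and bounded, and by \eqref{drop},
$$
\|w(t)\|_\infty\ge1,\qquad 0\le E(w(t))\le E(w(T))<E(u)\qquad\text{for }t\ge T .
$$

\emph{Step 3. Its limit.}
Since $\int_T^\infty\|w_t\|_2^2\,dt<\infty$, there are times $t_j\to\infty$ with $\|w_t(t_j)\|_2\to0$. The identity
$$
\Big(\frac12-\frac1p\Big)\dpr{Aw}{w}=E(w)+\frac1p\dpr{w_t}{w}
$$
shows that $w(t_j)$ is bounded in $H^{1,s}$. By Lemma \ref{le:comp}, a subsequence converges in $L^p$ to some $\tilde u$. Since $w=A^{-1}(w^q-w_t)$, it converges in $H^{1,s}$, and $\tilde u$ solves \eqref{eq}. By \eqref{smooth}, $\tilde u\neq0$.

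Thus $\tilde u$ is a positive solution with $E(\tilde u)<E(u)$. By \eqref{poh}, $\|\tilde u\|_p<\|u\|_p$ and $\|\tilde u\|_2<\|u\|_2$. So Lemma \ref{le:family}(ii) applies at $t_j$ for large $j$, and it gives
$$
\frac{\|\tilde u\|_p}{\|\tilde u\|_2}\le\frac{\|u\|_p}{\|u\|_2}.
$$
By \eqref{poh}, this means $\|\tilde u\|_p^{1-p/2}\le\|u\|_p^{1-p/2}$, that is, $\|\tilde u\|_p\ge\|u\|_p$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nd}]
Let $v$ be an eigenfunction of $L$ with eigenvalue $\la\le0$, orthogonal to $u_x$ and $u_y$. By Lemma \ref{le:basic}(iii), its odd parts in $x$ and in $y$ vanish. So $v\in L^2_a$, and by Proposition \ref{prop:gap} it is a multiple of $\psi_*$.
\end{proof}

\section{Uniqueness of the waves}\label{sec:uniq}

Let $\mathcal B$ be the set of bell-shaped functions with $\|w\|_p=1$. It is a closed and connected subset of $L^p$. The map
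$$
\Psi(w)=\frac{A^{-1}|w|^q}{\|A^{-1}|w|^q\|_p}
$$
is $C^1$ on $L^p_a\setminus\{0\}$ and preserves $\mathcal B$. Its fixed points in $\mathcal B$ correspond bijectively to the bell-shaped positive solutions $u$, through $w=u/\|u\|_p$.

\begin{lemma}\label{le:attr}
Every fixed point of $\Psi$ in $\mathcal B$ attracts a neighborhood of itself in $L^p_a$.
\end{lemma}

\begin{proof}
Let $w=u/\|u\|_p$ be the fixed point, and let $Tz=qA^{-1}(u^{q-1}z)$. This operator is compact on $L^p_a$, since $\ck\in L^1$ and $u\in C_0$. We have
$$
\Psi'(w)z=Tz-\dpr{w^q}{Tz}w,\qquad \dpr{u^q}{Tz}=q\dpr{u^q}{z}.
$$
So $\Psi'(w)$ annihilates $u$, and it coincides with $T$ on the invariant complement $\{z:\dpr{u^q}{z}=0\}$. Let $Tz=\mu z$, with $\mu\ne0$ and $z\ne0$ in this complement. Then $z\in H^{1,s}$ and $\mu Az=qu^{q-1}z$. Hence $\mu>0$, and we may take $z$ real. Moreover,
$$
\dpr{Lz}{z}=(1-\mu)\dpr{Az}{z},\qquad\dpr{Lu}{z}=0,\qquad\dpr{Lu}{u}<0 .
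$$
If $\mu\ge1$, then $L\le0$ on $\spn[u,z]$, contrary to Proposition \ref{prop:gap}. So $\Psi'(w)$ has spectral radius less than one. In an equivalent norm, $\Psi$ is therefore a contraction near $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uniq}]
For $w\in\mathcal B$ let $Q(w)=\dpr{w^q}{A^{-1}w^q}$. By the H\"older and Cauchy--Schwarz inequalities,
$$
Q(w)\le\|A^{-1}w^q\|_p=\dpr{\Psi(w)^q}{A^{-1}w^q}\le Q(\Psi(w))^{1/2}Q(w)^{1/2}.
$$
Hence $Q(\Psi(w))\ge Q(w)$. Equality forces equality in H\"older's inequality, that is, $\Psi(w)=w$.

Along an orbit $\Psi^k(w)$, the denominators in the definition of $\Psi$ are at least $Q(w)>0$. So the iterates with $k\ge1$ are bounded in $H^{1,s}$. By Lemma \ref{le:comp}, they have a limit point $w_*\in\mathcal B$. Since $Q$ is monotone along the orbit, $Q(\Psi(w_*))=Q(w_*)$, so $w_*$ is a fixed point. By Lemma \ref{le:attr}, the whole orbit converges to $w_*$.

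Thus the basins of attraction of the fixed points cover $\mathcal B$. They are disjoint, and they are open in $\mathcal B$ by Lemma \ref{le:attr}. Since $\mathcal B$ is connected, there is exactly one fixed point. Together with Lemma \ref{le:basic}(i), this proves the first assertion.

The Weinstein functional $J[w]=\dpr{Aw}{w}/\|w\|_p^2$ attains its minimum on $H^{1,s}\setminus\{0\}$, see \cite[Proposition 3.1]{GHS}, and a multiple of any minimizer solves \eqref{profile}. Every nonzero solution $v$ satisfies $E(v)=(\frac12-\frac1p)J[v]^{p/(p-2)}$. So ground states exist, and they minimize $J$. Let $v$ be one. Since $J[|v|]\le J[v]$, the function $|v|$ is also a minimizer, with the same Lagrange multiplier. It is therefore a translate of $\phi$. Finally,
$$
\big|\ck*(|v|^{p-2}v)\big|=|v|=\ck*|v|^{p-1},
$$
and $\ck>0$ forces $v$ to have constant phase.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
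For $a,b>0$,
$$
J[w(\cdot/a,\cdot/b)]=(ab)^{1-2/p}\,\frac{a^{-2}\|w_x\|_2^2+b^{-2s}\|D_y^sw\|_2^2+\|w\|_2^2}{\|w\|_p^2}.
$$
By the weighted arithmetic-geometric mean inequality, the minimum over $a,b$ is attained. It equals a fixed multiple of $\big(\|w\|_2^{\vartheta_0}\|w_x\|_2^{\vartheta_1}\|D_y^sw\|_2^{\vartheta_2}/\|w\|_p\big)^2$. So the optimizers of \eqref{gn} are the dilates of the minimizers of $J$, and these minimizers are the multiples of the ground states.
\end{proof}

\section{Other dimensions}\label{sec:dim}

\begin{proof}[Proof of Theorem \ref{th:dim}]
Let first $n=1$, and set $\nu=\frac n2+\frac m{2s}$. Axial symmetry now means evenness in $x$ and radial symmetry in $y$. Section \ref{sec:prelim} uses only that the kernel of $P_t$ is a self-similar mixture of Gaussians and that $\nu(p-2)<p$. The moving plane argument and Lemma \ref{le:basic}(iii) apply to every direction in $\R^m$. In particular, an eigenfunction with eigenvalue $\la\le0$ which is orthogonal to all first derivatives of $u$ is invariant under all these reflections. So it is axially symmetric.

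We regard radial functions of $y$ as functions of the volume $\varrho$ of the ball of radius $|y|$, and we put $Ig(\varrho)=\int_0^\varrho g$. This is the integral of $g$ over that ball. Since $P_t$ maps the indicator function of a ball to a radially decreasing function, \eqref{pos} still holds. With $\varrho$ in place of $y$, the only step of Sections \ref{sec:cones}--\ref{sec:uniq} which depends on the dimension is the representation \eqref{green}. We now verify it.

On radial functions, $\Delta_y=\p_\varrho\,\sigma\,\p_\varrho$, where $\sigma(\varrho)$ is the square of the area of the sphere. So $R=\la^2(\la^2-\Delta_y)^{-1}$ has the kernel $g_1(\min(\varrho,\varrho'))\,g_2(\max(\varrho,\varrho'))$. Here $g_1$ and $g_2$ are suitably normalized positive radial solutions of $\Delta_yg=\la^2g$. The first is regular and increasing, and the second is decreasing and integrable. Put
$$
k_1(\varrho)=\int_0^\varrho g_1,\qquad k_2(\varrho)=\int_\varrho^\infty g_2,
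$$
so that $\sigma g_1'=\la^2k_1$ and $-\sigma g_2'=\la^2k_2$. Since $R1=1$,
$$
R1_{[0,\varrho]}(\varrho')=\begin{cases}1-g_1(\varrho')k_2(\varrho),&\varrho'<\varrho,\\ g_2(\varrho')k_1(\varrho),&\varrho'>\varrho.\end{cases}
$$
Applying \eqref{parts} to $IR\beta(\varrho)=\int_0^\infty\beta\,R1_{[0,\varrho]}$ gives \eqref{green} with $d\mu=\la^2\sigma^{-1}d\varrho$. The function $k_1$ is increasing and convex with $k_1(0)=0$, and $k_2$ is positive and decreasing. These are the properties used in Lemma \ref{le:frac}, so the case $n=1$ follows.

For $n=0$ the same proof applies with the variable $x$ deleted. The $TP_2$ condition on weights and all conditions of monotonicity in $x$ are then void, so Proposition \ref{prop:weight} is not needed. In Lemma \ref{le:corr} one has $h=0$ from the outset.
\end{proof}

\end{document}
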